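# Rationality of the Ueno–Campana varieties E⁴/μ₆ and E⁵/μ₆

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be the elliptic curve with $j=0$, and let $\mu_6$ act diagonally on $E^n$. We prove that $E^4/\mu_6$ and $E^5/\mu_6$ are rational. These were the two remaining cases of the rationality problem for varieties of Ueno type. The proof identifies $E^5/\mu_6$ birationally with the total space of a family of marked del Pezzo surfaces of degree one carrying an automorphism of order three. The base of this family is birational to $E^3/\mu_6$.

## 1. Introduction

Let $k$ be a field of characteristic $\ne 2,3$. Let $E$ be the elliptic curve $y^2=x^3+1$, on which $\mu_6$ acts by $\zeta\cdot(x,y)=(\zeta^2x,\zeta^3y)$. Put
$$Y_n=E^n/\mu_6\qquad\text{(diagonal action)}.$$
Replacing $E$ by a twist $y^2=x^3+b$ does not change $Y_n$. The blow-up of $Y_n$ at its singular points is the smooth projective variety usually denoted $X_{n,6}$.

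### Previous results

Over $\mathbb C$, consider the diagonal quotient of the $n$-th power of an elliptic curve by a group $\Gamma$ of automorphisms fixing the origin. Ueno [U] showed that it is not rational when $n\ge|\Gamma|$. The problem of deciding the cases $n<|\Gamma|$ goes back to Ueno and Campana [Ca]. The following was known.

- For $n\le 2$, rationality is classical.
- For $|\Gamma|=4$ and $n=3$, unirationality is due to Catanese–Oguiso–Truong [COT] and rationality to Colliot-Thélène [CT].
- $Y_3$ is rational (Oguiso–Truong [OT]).
- $Y_4$ is unirational (Catanese–Oguiso–Verra [COV]).
- $Y_5$ is rationally connected (Kollár–Larsen [KL]; see also [O1]).
- Mellit [Me] deduced the rationality of $Y_4$ and $Y_5$ from three conjectures on counts of rational curves, supported by computer experiments.

Whether $Y_4$ and $Y_5$ are rational is asked in [COV, Questions 1.3, 1.4], [O1, Question 4.7] and [O2, Remark 1.3]. The first and last of these also ask whether $Y_5$ is unirational. (The preprint arXiv:2608.03255 announces that rational connectedness implies unirationality in characteristic zero. We have not checked that claim and do not use it. It would not give rationality.)

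### New results

**Theorem A.** *Suppose that $k$ has characteristic $\neq 2,3$ and contains a primitive cube root of unity. Then there are $k$-birational equivalences*
$$Y_4\sim Y_3\times\mathbb P^1,\qquad Y_5\sim Y_3\times \mathbb P^2 .$$
*In particular, $Y_4$ and $Y_5$ are rational over $k$.*

**Theorem B.** *Over every field of characteristic $\ne2,3$, for example over $\mathbb Q$, the varieties $Y_4$ and $Y_5$ are unirational.*

**Corollary C.** *Over $\mathbb C$ the following hold.*

1. *Let $F$ be an elliptic curve, $\Gamma\subset\operatorname{Aut}(F,0)$ a subgroup, and $n\geq 1$. Then $F^n/\Gamma$ is rational if and only if $n<|\Gamma|$.*
2. *There is a smooth projective rational fivefold with a primitive biregular automorphism of positive entropy.*
3. *The abelian fivefold $E^5$ has degree of irrationality exactly $6$.*

In (2), *primitive* means that the automorphism preserves no nontrivial rational fibration. The rational examples of [OT] and [O1] have dimension three or even dimension.

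### The method

We use the idea by which Dolgachev, van Geemen and Kondō uniformize the moduli space of cubic surfaces [DGK, §§6–7]. They fix an isometry $\rho$ of order three, which makes a lattice into a module over the Eisenstein integers. For a period point compatible with $\rho$, the Torelli theorem produces an automorphism of the corresponding K3 surface. A Lefschetz number computation shows that this automorphism preserves every fibre of an elliptic pencil. So the surface has the form $y^2=x^3+f(t)$, and is birational to a quotient $(C\times E)/\mu_6$.

We apply this mechanism to the lattice $E_8$ and to del Pezzo surfaces of degree one with an anticanonical curve. The space of compatible periods, a ball quotient in [DGK], now becomes $Y_4$. Thus $Y_4$ parametrizes marked surfaces together with a member of the anticanonical pencil. It follows that $Y_5$ parametrizes marked surfaces together with a point. A marked surface is a blow-up of the plane over its field of definition, so it remains only to show that the moduli space of these surfaces is rational. A vector of square $-4$ in the lattice identifies that space birationally with $Y_3$.

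Two ingredients come from [Me]: the family of rational curves on $Y_4$ attached to $E_8$, and the use of an abelian subvariety of codimension one as a section of such a family. The Torelli argument replaces his conjectural curve count for $Y_4$. For $Y_5$ we use surfaces instead of curves, so his conjectures for that case are not needed.

In §§2–5 we fix a primitive cube root of unity $\omega\in k$, except in Lemma 2. The letter $K$ denotes an extension field of $k$.

## 2. The varieties $Y_n$ as moduli spaces

Let $R=\mathbb Z[\rho]$, with $\rho^2+\rho+1=0$, be the ring of Eisenstein integers. An elliptic curve $F/K$ with $j(F)=0$ has an equation $y^2=x^3+b$. Its automorphism group $\mu_6$ acts faithfully on the tangent line at the origin. We let $\rho$ act on $F$ by
$$[\omega]:(x,y)\mapsto(\omega x,y).$$
This is the unique automorphism acting by $\omega$ on that tangent line. Hence every isomorphism between two such elliptic curves is $R$-linear.

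For a free $R$-module $M$ of rank $n\ge1$, put
$$A_M=\operatorname{Hom}_R(M,E)\cong E^n,\qquad Y_M=A_M/\mu_6\cong Y_n .$$
Let $A_M^\circ$ be the dense open subset on which $\mu_6$ acts freely, and let $Y_M^\circ$ be its quotient.

An **$M$-curve** over $K$ is a pair $(F,\phi)$, where $F/K$ is an elliptic curve with $j=0$ and $\phi:M\to F(K)$ is $R$-linear. It is **rigid** if no nontrivial automorphism of $F$ fixes $\phi$.

**Lemma 1.** *The set $Y_M^\circ(K)$ is in bijection with the set of $K$-isomorphism classes of rigid $M$-curves over $K$. The bijection is compatible with extension of $K$.*

*Proof.* The map $A_M^\circ\to Y_M^\circ$ is a $\mu_6$-torsor. So a $K$-point of $Y_M^\circ$ is the same as an isomorphism class of pairs consisting of a $\mu_6$-torsor $T$ over $K$ and an equivariant map $T\to A_M^\circ$.

Torsors correspond to twists $F$ of $E_K$, via $T=\operatorname{Isom}(F,E_K)$. By Galois descent, the equivariant maps $T\to A_M$ are exactly the maps $\iota\mapsto\iota\circ\phi$ with $\phi\in\operatorname{Hom}_R(M,F(K))$. Such a map lands in $A_M^\circ$ exactly when $(F,\phi)$ is rigid. ∎

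For completeness we include a proof of the result of [OT] that we need.

**Lemma 2.** *$Y_3$ is rational over any field of characteristic $\neq2,3$.*

*Proof.* Let $(x_i,y_i)$ be the coordinates on the $i$-th factor. The functions
$$\lambda=y_1^2/x_1^3,\qquad \xi_i=x_i/x_1,\qquad \eta_i=y_i/y_1\qquad(i=2,3)$$
are invariant. Since $x_1^3=1/(\lambda-1)$ and $y_1^2=\lambda/(\lambda-1)$, the field $k(E^3)$ has degree at most $6$ over the field they generate. So they generate $k(Y_3)$.

The equations $y_i^2-y_1^2=x_i^3-x_1^3$ give $\lambda(\eta_i^2-1)=\xi_i^3-1$. Thus $\lambda$ is redundant, and
$$a(\eta_2^2-1)=b(\eta_3^2-1),\qquad\text{where } a=\xi_3^3-1,\quad b=\xi_2^3-1 .$$
Put $u=\eta_2-1$ and $s=(\eta_3-1)/u$. The relation becomes
$$u(a-bs^2)=2(bs-a).$$
Since $s\ne0,1$, the elements $a-bs^2$ and $bs-a$ cannot both vanish. Hence $u\in k(\xi_2,\xi_3,s)$, and $k(Y_3)=k(\xi_2,\xi_3,s)$. ∎

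## 3. Del Pezzo surfaces of degree one and their periods

### 3.1. The lattice

Let $I$ be the lattice with orthogonal basis $e_0,\dots,e_8$, where $e_0^2=1$ and $e_i^2=-1$ for $i>0$. Put
$$\kappa=-3e_0+e_1+\dots+e_8,\qquad \Lambda=\kappa^\perp .$$
Then $\kappa^2=1$, we have $I=\mathbb Z\kappa\oplus\Lambda$, and $\Lambda$ is the negative definite $E_8$ lattice. A *root* is a vector of $\Lambda$ of square $-2$.

Let $s_0,\dots,s_7$ be the reflections of $I$ in the simple roots
$$\alpha_0=e_0-e_1-e_2-e_3,\qquad \alpha_i=e_i-e_{i+1}\quad(1\le i\le7).$$
Put
$$c=s_1s_3s_5s_7,\qquad c'=s_0s_2s_4s_6,\qquad \rho=(cc')^{10}.$$
Both $c$ and $c'$ are products of commuting reflections, so they are involutions. The product $cc'$ is a Coxeter element, whose eigenvalues on $\Lambda$ are the primitive 30th roots of unity. Therefore $\rho$ is an isometry of $I$ that fixes $\kappa$ and satisfies $\rho^2+\rho+1=0$ on $\Lambda$. It makes $\Lambda$ a free $R$-module of rank $4$.

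Define
$$q=2e_0-e_1-e_2-e_3-e_4,\qquad v=q+2\kappa .$$
Since $q^2=0$ and $q\cdot\kappa=-2$, we have $v\in\Lambda$ and $v^2=-4$.

**Lemma 3.** *The $R$-module $N=\Lambda/Rv$ is free of rank $3$, and every root has nonzero image in $N$.*

*Proof.* For $a\in R$ and $w\in\Lambda$ we have $(aw)^2=|a|^2w^2$. So $Rv$ contains no root.

If $v=aw$, then $|a|^2\in\{1,2\}$ because $\Lambda$ is even. As $2$ is not a norm from $R$, the element $a$ is a unit. Thus $v$ is a primitive vector of a free module over the principal ideal domain $R$. ∎

### 3.2. Marked surfaces

A **marked surface** over $K$ is a pair $(S,m)$ of the following kind. The surface $S$ is a smooth del Pezzo surface of degree one over $K$. The map $m:I\to\operatorname{Pic}S$ is a homomorphism with $m(\kappa)=K_S$ that induces an isometry of $I$ onto $\operatorname{Pic}S_{\bar K}$. An isomorphism $(S,m)\to(S',m')$ is an isomorphism $g:S\to S'$ with $g_*m=m'$.

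We use three standard facts ([De]; [Ma, Chapter IV]).

**(D1)** The blow-up of eight distinct points of $\mathbb P^2$ is a del Pezzo surface if and only if no three are collinear, no six lie on a conic, and no cubic through all eight is singular at one of them.

**(D2)** Every class $D$ on $S_{\bar K}$ with $D^2=D\cdot K_S=-1$ is the class of a $(-1)$-curve. For any marking $m$, the linear system $|m(e_0)|$ presents $S$ as the blow-up of $\mathbb P^2_K$ at eight $K$-points $p_i$, with exceptional classes $m(e_i)$.

**(D3)** The linear system $\mathcal P(S)=|-K_S|$ is a pencil with a single base point $o\in S(K)$. Its members are geometrically integral curves of arithmetic genus one.

These have the following consequences.

- *A marked surface has no nontrivial automorphism.* By (D2), an automorphism comes from a projective transformation fixing all the $p_i$. So an isomorphism between marked surfaces is unique if it exists.
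- *Taking the tangent line at $o$ is an isomorphism $\mathcal P(S)\to\mathbb P(T_oS)$.* Indeed $K_S^2=1$, so any two members are smooth and transverse at $o$.
- *No $(-1)$-curve passes through $o$.* Such a curve has anticanonical degree one. It would therefore be contained in the member of $\mathcal P(S)$ through a second point of it, contradicting (D3).

### 3.3. Periods

Let $F$ be a smooth member of $\mathcal P(S)$ defined over $K$. We regard it as an elliptic curve with origin $o$. Its **period** is the homomorphism $\phi_F:\Lambda\to F(K)$ defined by
$$m(x)|_F\cong\mathcal O_F\big([\phi_F(x)]-[o]\big).$$
Since $-K_S|_F\cong\mathcal O_F([o])$, the period determines the restriction of every divisor class. Explicitly, for $x\in I$ and $d=-x\cdot\kappa$,
$$m(x)|_F\cong\mathcal O_F\big([\phi_F(x+d\kappa)]+(d-1)[o]\big).\tag{1}$$

Call a homomorphism $\Lambda\to F(K)$ **regular** if its kernel contains no root. The following Torelli theorem is classical; see [Mé], and compare [Lo] and [Mc]. We give the proof because we need it over arbitrary fields.

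**Proposition 4.**

(a) *The period $\phi_F$ is regular.*

(b) *Let $F/K$ be an elliptic curve and $\phi:\Lambda\to F(K)$ a regular homomorphism. Then there is a marked surface over $K$ containing $F$ as an anticanonical curve, with base point the origin of $F$ and with period $\phi$.*

(c) *Let $(S,m)$ and $(S',m')$ be marked surfaces over $K$, with smooth anticanonical curves $F$ and $F'$. Every $K$-isomorphism of elliptic curves $h:F\to F'$ with $h\circ\phi_F=\phi_{F'}$ extends to a $K$-isomorphism $(S,m)\to(S',m')$.*

*Proof.* (a) Let $\alpha$ be a root. By (D2), $m(\alpha-\kappa)$ is the class of a $(-1)$-curve. By (1), this curve meets $F$ at the point $\phi_F(\alpha)$. That point is therefore not $o$.

(b) Define a homomorphism $\Phi:I\to\operatorname{Pic}F$ by the right side of (1), with $\phi$ in place of $\phi_F$. Embed $F$ in $\mathbb P^2_K$ by the line bundle $\Phi(e_0)$, which has degree three. Put $p_i=\phi(e_i+\kappa)$, so that $\Phi(e_i)=\mathcal O_F([p_i])$.

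We check that the $p_i$ are distinct and satisfy (D1).

- If $p_i=p_j$ with $i\ne j$, then $\Phi(e_i-e_j)$ is trivial.
- If $p_i,p_j,p_l$ are collinear, then $\Phi(e_0-e_i-e_j-e_l)$ is trivial.
- If six of the points lie on a conic, then $\Phi(2e_0-e_{i_1}-\dots-e_{i_6})$ is trivial.
- A cubic through all eight points and singular at $p_i$ is different from $F$. It therefore cuts out the divisor $[p_i]+\sum_j[p_j]$ on $F$, and $\Phi(3e_0-e_i-\sum_{j=1}^8e_j)$ is trivial.

In each case $\phi$ would kill a root. So the blow-up $S$ of the $p_i$ is a del Pezzo surface, with its standard marking $m$.

The strict transform of $F$ is anticanonical and isomorphic to $F$. We have $m(x)|_F\cong\Phi(x)$ for each basis vector $x=e_i$, hence for all $x\in I$. Taking $x=-\kappa$ shows that the base point is the origin of $F$. Taking $x\in\Lambda$ shows that the period is $\phi$.

(c) By (1), $h$ carries $m(x)|_F$ to $m'(x)|_{F'}$ for all $x\in I$. The blow-down in (D2) embeds $F$ as a plane cubic by the complete linear system of $m(e_0)|_F$. The point $p_i$ is the unique point of $F$ with class $m(e_i)|_F$. The same holds for $F'$.

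So $h$ is induced by a projective transformation over $K$ taking each $p_i$ to $p_i'$. This transformation lifts to the required isomorphism of blow-ups. ∎

By (c), an automorphism of the elliptic curve $F$ that fixes $\phi_F$ extends to an automorphism of $(S,m)$. Hence
$$\text{the pair }(F,\phi_F)\text{ has no nontrivial automorphism.}\tag{2}$$

### 3.4. A distinguished anticanonical curve

**Lemma 5.** *Every marked surface $(S,m)$ over $K$ has a member $F_*\in\mathcal P(S)$, defined over $K$ and possibly singular, such that for each smooth member $F$,*
$$\phi_F(v)=0\iff F=F_* .$$
*The formation of $F_*$ is compatible with isomorphisms of marked surfaces and with field extensions.*

*Proof.* The system $|m(q)|$ is the base-point-free pencil coming from the conics through $p_1,\dots,p_4$. Its singular members are unions of two $(-1)$-curves. So its member $Q$ through $o$ is a smooth rational curve. Define $F_*$ to be the unique member of $\mathcal P(S)$ tangent to $Q$ at $o$.

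Let $F$ be a smooth member. Since $Q\cdot F=2$, the curve $Q$ cuts out a divisor $[o]+[r]$ on $F$. Formula (1) with $x=q$ and $d=2$ gives $r=\phi_F(v)$. Thus $\phi_F(v)=0$ exactly when $F$ is tangent to $Q$ at $o$. ∎

## 4. The automorphism of order three

The next proposition is the step modelled on [DGK, §6].

**Proposition 6.** *Let $(S,m)$ be a marked surface over $K$. Suppose that one smooth member $F\in\mathcal P(S)$ has $j(F)=0$ and an $R$-linear period. Then the same is true of every smooth member of $\mathcal P(S)$, over every extension of $K$.*

*Proof.* We may assume that $K$ is algebraically closed and that the member in question is defined over $K$.

The pair $(S,m\rho)$ is also a marked surface. With respect to this marking, $F$ has period $\phi_F\circ\rho=[\omega]\circ\phi_F$. By Proposition 4(c), the automorphism $[\omega]$ of $F$ extends to an automorphism $\sigma$ of $S$ with
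$$\sigma_*m=m\rho. \tag{3}$$
The cube of $\sigma$ preserves the marking, so $\sigma$ has order three.

As $3$ is invertible in $K$, the fixed locus $S^\sigma$ is a disjoint union of points and smooth curves. Its $\ell$-adic Euler characteristic is the Lefschetz number of $\sigma$. (In positive characteristic this is [DL, Theorem 3.2].)

The odd cohomology of $S$ vanishes, and $H^2$ is spanned by divisor classes. The trace of $\rho^{\pm1}$ on $I=\mathbb Z\kappa\oplus\Lambda$ is $1-4=-3$. Therefore
$$\chi(S^\sigma)=1-3+1=-1 .$$
It follows that $S^\sigma$ contains a smooth curve of genus at least two.

By (D3), this curve lies in no member of $\mathcal P(S)$. So infinitely many members contain a fixed point other than $o$, and each of these members is preserved by $\sigma$. Hence $\sigma$ acts trivially on $\mathcal P(S)\cong\mathbb P(T_oS)$. The differential $d\sigma_o$ is therefore a scalar. Restricting to $T_oF$ shows that the scalar is $\omega$.

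Now let $F'$ be any smooth member. Then $\sigma|_{F'}$ fixes the origin and acts by $\omega$ on the tangent line. So $j(F')=0$ and $\sigma|_{F'}=[\omega]$. Restricting (3) to $F'$ gives $\phi_{F'}\circ\rho=[\omega]\circ\phi_{F'}$. ∎

## 5. Proof of Theorem A

Put $K_0=k(Y_N)$. By Lemmas 2 and 3, $K_0\cong k(Y_3)$ is purely transcendental of degree three over $k$.

By Lemma 1, the generic point of $Y_N$ gives a rigid $N$-curve $(F_0,\phi_0)$ over $K_0$. We regard $\phi_0$ as an $R$-linear map on $\Lambda$ that kills $v$.

This map is regular. Indeed, a root has nonzero image in $N$ by Lemma 3. Evaluation at that image is a nonzero homomorphism $A_N\to E$, so it does not vanish at the generic point.

Proposition 4(b) gives a marked surface $(S_0,m_0)$ over $K_0$ containing $F_0$ with period $\phi_0$. By Lemma 5, $F_0$ is the distinguished member of $\mathcal P(S_0)$.

We have $\mathcal P(S_0)\cong\mathbb P^1_{K_0}$, and $S_0$ is a blow-up of $\mathbb P^2_{K_0}$. Also $Y_\Lambda\cong Y_4$ and $Y_{\Lambda\oplus R}\cong Y_5$. So Theorem A follows from the next statement.

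**Theorem 7.** *There are isomorphisms of fields over $k$*
$$k(Y_\Lambda)\cong K_0(\mathcal P(S_0)),\qquad k(Y_{\Lambda\oplus R})\cong K_0(S_0).$$

*Proof.* We treat the two cases together:
$$\text{(i) } Z=\mathcal P(S_0),\ M=\Lambda;\qquad\qquad \text{(ii) } Z=S_0,\ M=\Lambda\oplus R .$$
Put $\Omega=K_0(Z)$, and let $z\in Z(\Omega)$ be the generic point. In both cases
$$\operatorname{trdeg}_k\Omega=\operatorname{rank}_RM=\dim Y_M. \tag{4}$$

*Step 1: an $\Omega$-point of $Y_M$.* The point $z$ determines a member $F$ of $\mathcal P(S_0)$ over $\Omega$. In case (i) it is $z$ itself, and in case (ii) it is the member through $z$. In either case $F$ is a base change of the generic member of the pencil. It is smooth, because the pencil has the smooth member $F_0$.

By Proposition 6, $(F,\phi_F)$ is a $\Lambda$-curve over $\Omega$. Define $\psi:M\to F(\Omega)$ by
$$\psi=\phi_F\ \text{ in case (i)},\qquad \psi(x,a)=\phi_F(x)+a\cdot z\ \text{ in case (ii)}.$$
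By (2), $(F,\psi)$ is a rigid $M$-curve. It defines a $k$-morphism $\operatorname{Spec}\Omega\to Y_M^\circ$. Let $L\subset\Omega$ be the residue field of the image point.

We will prove that $L=\Omega$. By (4), the image point must then be the generic point of $Y_M$. This gives $k(Y_M)=\Omega$, as required.

*Step 2: the surface descends to $L$.* By Lemma 1, there is a rigid $M$-curve $(F',\psi')$ over $L$ whose base change to $\Omega$ is isomorphic to $(F,\psi)$. The map $\psi'|_\Lambda$ is regular, by Proposition 4(a) applied over $\Omega$. So Proposition 4(b) gives a marked surface $(S',m')$ over $L$ containing $F'$ with period $\psi'|_\Lambda$.

By Proposition 4(c), there is an isomorphism
$$g:(S',m')\otimes_L\Omega\ \longrightarrow\ (S_0,m_0)\otimes_{K_0}\Omega$$
that carries $F'$ to $F$. In case (ii) it also carries the $L$-point $\psi'(0,1)$ to $z$.

*Step 3: $K_0\subset L$.* Let $F'_*$ be the distinguished member of $\mathcal P(S')$. By Lemma 5 it is defined over $L$, and $g$ carries it to $F_0\otimes_{K_0}\Omega$. Thus $F'_*$ is smooth, and $(F'_*,\phi_{F'_*})$ becomes isomorphic to $(F_0,\phi_0)$ over $\Omega$. In particular it is a rigid $N$-curve over $L$.

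By Lemma 1, it defines a morphism $\operatorname{Spec}L\to Y_N^\circ$, and the two composites
$$\operatorname{Spec}\Omega\to\operatorname{Spec}L\to Y_N^\circ,\qquad \operatorname{Spec}\Omega\to\operatorname{Spec}K_0\to Y_N^\circ$$
are equal. As $K_0$ is the function field of $Y_N$, this says that $K_0\subset L$ inside $\Omega$.

*Step 4: $L=\Omega$.* By Step 3, the $N$-curves $(F'_*,\phi_{F'_*})$ and $(F_0,\phi_0)\otimes_{K_0}L$ define the same $L$-point of $Y_N^\circ$. By Lemma 1 they are isomorphic over $L$. Proposition 4(c) gives an isomorphism
$$(S',m')\cong(S_0,m_0)\otimes_{K_0}L$$
over $L$. Isomorphisms of marked surfaces are unique, so its base change to $\Omega$ is $g$.

Thus $g$ is defined over $L$. So are $F'$ and, in case (ii), the point $\psi'(0,1)$. By Step 2 it follows that $z\in Z(L)$. Since $z$ is the generic point of $Z$, its coordinates generate $\Omega$ over $K_0$. Hence $L=\Omega$. ∎

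The proof gives an equality of fields, so no separability question arises in positive characteristic.

## 6. Proof of Theorem B

By Theorem A we may assume that $k$ contains no primitive cube root of unity. Put $k'=k(\omega)$. In this section $K$ denotes an extension of $k$ that also contains no primitive cube root of unity. Write $K'=K\otimes_kk'$, and let $\tau$ generate $\operatorname{Gal}(K'/K)$.

We carry out the proof of Theorem 7 compatibly with $\tau$, using the involution $c$ of §3.1. It fixes $e_0$ and acts on $e_1,\dots,e_8$ by the permutation $(12)(34)(56)(78)$. Hence it fixes $\kappa$, $q$ and $v$. Moreover
$$c\rho c=(c'c)^{10}=\rho^{-1}.$$
So $c$ induces antilinear involutions of the $R$-modules $\Lambda$ and $N$. We extend it to $\Lambda\oplus R$ by complex conjugation on $R$.

**Forms over $k$.** Let $M$ be a free $R$-module of rank $n$ with an antilinear involution $c$. Galois conjugation on points of $E$ is also antilinear. So $\phi\mapsto\tau\circ\phi\circ c$ is a descent datum on the $k'$-variety $A_M$. It normalizes $\mu_6$, and so defines a $k$-form $Y_M^c$ of $Y_M$. For $R^n$ with coordinatewise conjugation, this form is $Y_n$.

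By Hilbert's Theorem 90, $M\otimes\mathbb Q$ has a basis over $\mathbb Q(\rho)$ that is fixed by $c$. Hence there are injective $R$-linear maps $R^n\to M\to R^n$ commuting with the involutions. They induce isogenies of abelian varieties, and therefore dominant $k$-morphisms
$$Y_n\to Y_M^c\to Y_n. \tag{5}$$

**Twisted objects.** A *twisted $M$-curve* over $K$ is an elliptic curve $F/K$ with $j=0$, together with an $R$-linear map $\phi:M\to F(K')$ satisfying $\tau\phi=\phi c$. A *twisted marked surface* is a surface $S/K$ with a marking $m$ of $S_{K'}$ satisfying $\tau m=mc$. On such a surface, the period of any smooth anticanonical curve defined over $K$ satisfies $\tau\phi=\phi c$.

We check that each statement used in the proof of Theorem 7 holds for twisted objects.

- *Lemma 1.* A $K$-point of the free part of $Y_M^c$ is the class of a rigid $M$-curve $(F,\phi)$ over $K'$ that is isomorphic to $({}^\tau F,\tau\phi c)$. By rigidity the isomorphism is unique, so it satisfies the cocycle condition. Thus $(F,\phi)$ descends to a twisted $M$-curve, unique up to isomorphism.
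- *Proposition 4(b).* Given a regular twisted $\Lambda$-curve $(F,\phi)$, construct $(S,m)$ over $K'$. The marked surface $({}^\tau S,\tau mc)$ contains $F_{K'}$ with period $\tau\phi c=\phi$. By Proposition 4(c), the identity of $F_{K'}$ extends to an isomorphism from this surface to $(S,m)$. By uniqueness it is a descent datum, and it is effective because $S$ is projective.
- *Proposition 4(c).* The extension over $K'$ is unique. So it commutes with $\tau$ and is defined over $K$.
- *Lemma 5.* Since $cq=q$, the curve $Q$ is defined over $K$. Hence so is $F_*$.
- *Proposition 4(a), statement (2) and Proposition 6.* These can be checked over $K'$.

Now put $K_0=k(Y_N^c)$. The generic point of $Y_N^c$ gives a twisted marked surface $S_0$ over $K_0$. Every field occurring in the proof of Theorem 7, case (ii), is a subfield of $\Omega=K_0(S_0)$. None contains a primitive cube root of unity, because $k$ is algebraically closed in $\Omega$. That proof therefore applies to twisted objects and gives
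$$k(Y^c_{\Lambda\oplus R})\cong K_0(S_0).$$

Since $c$ permutes $e_1,\dots,e_8$, the eight exceptional curves of $S_0$ form a Galois-stable set. Contracting them gives a form of $\mathbb P^2$ over $K_0$. It has a rational point, the image of $o$, so it is $\mathbb P^2_{K_0}$. Hence $Y^c_{\Lambda\oplus R}\sim Y_N^c\times\mathbb P^2$ over $k$.

Combining this with (5), we obtain dominant rational maps over $k$
$$Y_3\times\mathbb P^2\to Y_N^c\times\mathbb P^2\dashrightarrow Y^c_{\Lambda\oplus R}\to Y_5\to Y_4,$$
the last being a projection. By Lemma 2 the source is rational over $k$. ∎

## 7. Proof of Corollary C

(1) The order of $\Gamma$ is $1,2,3,4$ or $6$. For $n\ge|\Gamma|$ the quotient is not rational, by [U]. For $n<|\Gamma|$, the results listed in §1 cover every case except $|\Gamma|=6$ with $n=4,5$. Those two cases are Theorem A.

(2) Oguiso [O1, Corollary 4.6 and its proof] constructs primitive biregular automorphisms of positive entropy on the smooth projective varieties $X_{4,6}$ and $X_{5,6}$. Both varieties are rational by Theorem A.

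(3) By Alzati–Pirola [AP], every dominant rational map from a complex abelian variety of dimension $n$ to $\mathbb P^n$ has degree at least $n+1$. By Theorem A, the quotient map $E^5\to Y_5$ is a map of degree $6$ onto a rational variety. ∎

**Remark (comparison with Mellit's computations).** This remark is a consistency check and is not used above. Mellit [Me] counts by computer the rational curves through a general point of $Y_4$ attached to five Eisenstein lattices $M$ of rank four. Up to scaling, these lattices are
$$E_8,\qquad E_6\oplus A_2,\qquad D_4^2,\qquad D_4\oplus A_2^2,\qquad A_2^4 .$$
In our description, exactly one pencil $\mathcal P(S)$ passes through a general point of $Y_\Lambda$. An inclusion $M\subset\Lambda$ induces a map $Y_\Lambda\to Y_M$ of degree $[\Lambda:M]$. The expected count is therefore the number of $R$-stable even unimodular overlattices of $M$, multiplied by their index. This gives
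$$1\cdot1,\qquad 2\cdot3,\qquad 3\cdot4,\qquad 0,\qquad 8\cdot9,$$
in agreement with his experimental values $1,6,12,0,72$.
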